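\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbf E}
\newcommand{\PP}{\mathbf P}
\newcommand{\TT}{\mathbb T}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{\bf Inviscid limit and strong Feller property for Navier-Stokes equations driven by critical noise}
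\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract}

We study the Navier-Stokes (N-S) equations on $\TT^d$, $d\ge3$, with an additive Gaussian force which is white in time and has spectrum $|k|^{4-d}(\log|k|)^{-1-\alpha}$, for small $\alpha>0$. Up to the logarithm this force is scaling critical, so regularity structures do not apply. We prove that smooth approximations converge, locally in time, for every limiting viscosity $\nu\ge0$, and that the inviscid limit exists with the force kept fixed. The limit solves the Euler equations, is one derivative smoother than the time integral of the force, and has the energy spectrum predicted by the eddy viscosity of Forster, Nelson and Stephen. In three dimensions the strong Feller property holds for every $\nu\ge0$, including $\nu=0$.

\medskip
\noindent{\footnotesize{\bf Mathematics Subject Classification}: 60H15, 35Q30, 35Q31, 82C28}

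\noindent{\footnotesize{\bf Keywords}: stochastic Navier-Stokes equation, critical noise, inviscid limit, renormalisation group, strong Feller property}

\section{Introduction}
The equation studied here is the randomly forced incompressible N-S system on the torus $\TT^d$, $d\ge3$:
\begin{equation}\label{NS}
\partial_tu+\dv(u\otimes u)=\nu\Delta u-\nabla\mathsf p+\phi(|\nabla|)\xi,\qquad \dv u=0,\qquad u(0)=u_0.
\end{equation}
The unknowns are the velocity $u$ and the pressure $\mathsf p$, and $\xi$ is space-time white noise with its spatial mean removed. We allow $\nu=0$, which gives the Euler equations. The force is the same for all $\nu$:
\begin{equation}\label{noise}
\phi(r)^2=r^{4-d}\sigma(r),\qquad\sigma(r)=(\log r)^{-1-\alpha},\qquad\alpha>0.
\end{equation}
Without the logarithm it has exactly the scaling of the equation. It is then space-time white noise if $d=4$, and half a derivative rougher if $d=3$. A constant factor in front of $\phi$, however large, can be removed by rescaling time.

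Much is known when $\nu>0$ and the force is subcritical. For space-time white noise, solutions were constructed by Da Prato and Debussche \cite{DD02} in two dimensions. In three dimensions R.~Zhu and X.~Zhu \cite{ZZ15} constructed local solutions by regularity structures \cite{Hai14} and paracontrolled distributions \cite{GIP15}. In \cite{ZZ17}, the starting point of this work, they proved the strong Feller property in both cases by the method of Hairer and Mattingly \cite{HM18}. Later work gave global bounds and ergodicity in two dimensions \cite{HR24,HZ25}, and non-unique global solutions in three dimensions \cite{HZZ23}. The local theory behind these results needs the Laplacian, and it needs the nonlinearity to lose a power of the scale against it.

At the critical scaling there is no general theory, and most results let the coupling vanish as the cut-off is removed. For the Landau-Lifshitz noise, which has a Gaussian invariant measure, such limits were studied in \cite{CK21,JP24} and identified as linear equations in \cite{KRYZ25}. Gaussian fluctuations of the weakly coupled four-dimensional Anderson model were obtained in \cite{GR26,DS26}. A non-Gaussian critical limit is known for the linear multiplicative heat equation \cite{CSZ23}.

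The physics literature \cite{FNS77,DM79,YO86} predicts that the modes above frequency $r$ act on the lower ones as an eddy viscosity, the total viscosity being
\begin{equation}\label{FNS}
\bar\nu(r)^3=\nu^3+c_d\int_r^\infty\sigma(s)\frac{ds}s,\qquad
c_d=\frac{3(d-1)}{4(d+2)}\,\frac{|S^{d-1}|}{(2\pi)^d}.
\end{equation}
For the force \eqref{noise} and $\nu=0$ this equals $c_d\alpha^{-1}(\log r)^{-\alpha}$, which is positive at every scale. One may therefore ask whether the forced Euler equations behave like a parabolic equation, with all dissipation produced by the nonlinearity. Scale dependent diffusivities have been established for passive transport \cite{AV25,ABK26}, and transport noise creates an eddy viscosity in limits where the noise itself varies \cite{FL21,Agr26}. We know of no earlier result of this kind for the N-S equations with a fixed additive force.

We answer the question for small $\alpha$. Theorem \ref{main} shows that the classical solutions with a cut-off force converge in probability, for every limiting viscosity $\nu\ge0$. The limit $u^\nu$ does not depend on the cut-off and solves the nonlinear equation \eqref{NS} without counterterms. Moreover $u^\nu\to u^0$ as $\nu\to0$. The Euler solution $u^0$ lies in $\cC^{-1}$, although the time integral of the force lies in no $\cC^\eta$ with $\eta>-2$, and its energy spectrum is the one given by \eqref{FNS}. Theorem \ref{SF} extends the three dimensional strong Feller property of \cite{ZZ17} to this force and to zero viscosity.

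As in \cite{ZZ15,ZZ17}, the solutions exist up to a maximal time, which we do not show to be infinite. Uniqueness is proved in the class of Definition \ref{sol}, not among all weak solutions. The initial values lie in $\cC^{3/2}$, which the solution leaves at once. The strong Feller property thus concerns the transition probabilities from this space, and we do not construct a Markov semigroup.

The proof uses a discrete renormalisation group acting on analytic functionals, in the form introduced for subcritical SPDEs by Kupiainen \cite{Kup16}; see \cite{Duc21} for a continuous version. The squared Reynolds number at frequency $r$ is $\sigma/\bar\nu^3\le\alpha/(c_d\log r)$. The model is thus asymptotically free, like the one in \cite{GK85}, and for small $\alpha$ large fields occur at only finitely many scales. We never expand beyond second order in the noise. Instead we show that the effective stress is Lipschitz in the noise, in a norm which contracts under a change of scale, and use Gaussian concentration. That derivatives in the noise scale better is an idea of \cite{LOTT24}. Convergence then follows from the a priori bound by the Schwarz lemma, as in the fixed point theorem of Earle and Hamilton \cite{EH70}.

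Section 2 sets up one step of the renormalisation group and Section 3 controls its iteration. The solutions and the inviscid limit are constructed in Section 4, and Section 5 treats the strong Feller property. The Appendix contains the second order computation which produces $c_d$.

\section{N-S equation by the renormalisation group}

\subsection{Preliminaries on scales and norms}
We take $\TT^d=\mathbb R^d/\mathbb Z^d$, so that frequencies $k$ lie in $2\pi\mathbb Z^d$, and identify a function of $r=|k|$ with its Fourier multiplier. The Leray projection is $P$, and $\cC^\eta=B^\eta_{\infty,\infty}$. We write $\xi=\partial_tW$ on the canonical space. For $h\in\mathcal H=L^2(\mathbb R_+\times\TT^d)$ with zero spatial mean we put $W^h=W+\int_0^\cdot h$. Fix a smooth non-increasing $\chi$ with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$, a smooth probability density $\varrho$ supported in $(0,1)$, and a time horizon $T$. Set
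\[
q=\tfrac{d+1}2,\qquad p=100(d+2),\qquad\gamma=\tfrac1{10d},\qquad m_s=8^{5-s}(d+2)\quad(s=0,\dots,5).
\]
Further parameters, depending only on $d$, are chosen in the order $L,\delta,K,K',\beta,\Theta,\eps$. Here $L$ is a large power of $2$, and $\delta,\eps$ are small. Constants $C$ depend only on $d$, and constants $C_L$ also on $L$. Constants $C_*$ may depend on all parameters already chosen, but never on $\eps$.

\begin{definition}\label{prof}
A \emph{profile} is a pair of smooth functions $\sigma\ge0$, $\bar\nu>0$ on $[2,\infty)$, with $\bar\nu$ non-increasing, such that for $0\le l\le2m_0$
\[
r^l|\sigma^{(l)}|\le\frac{\eps\bar\nu^3}{\log r},\qquad
r^{l+1}|\bar\nu^{(l+1)}|\le\frac{\eps\bar\nu}{\log r},\qquad
\Big|\frac{r\bar\nu'}{\bar\nu}+\frac{c_d\sigma}{3\bar\nu^3}\Big|\le\Big(\frac\eps{\log r}\Big)^2.
\]
It stands for equation \eqref{NS} with $\phi=(r^{4-d}\sigma)^{1/2}$ and $\nu=\bar\nu(\infty)$.
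\end{definition}

Given a profile, let $A=-\bar\nu\Delta$, let $\cI=(\partial_t+A)^{-1}$ with zero initial value, and put
\[
z=\cI\phi P\xi,\qquad\cG=-\cI P\dv,\qquad
\cE a=\nabla a+\nabla a^T+\tfrac{2(d+1)}d(\dv a)\Id.
\]
Since $P\dv\cE u=\Delta u$ when $\dv u=0$, equation \eqref{NS} formally reads
\begin{equation}\label{mild}
u=y+z+\cG\big(u\otimes u+(\bar\nu-\nu)\cE u\big),\qquad y=e^{-tA}u_0.
\end{equation}

For a \emph{level} $j\ge1$ let $\ell_j=L^{-j}$, and let $\nu_j$ be the power of $2$ with $\nu_j\le\bar\nu(1/\ell_j)<2\nu_j$. Then $\nu_{j-1}/\nu_j\in\{1,2\}$. Put
\[
\tau_j=\ell_j^2/\nu_j,\qquad U_j=\delta\nu_j/\ell_j,\qquad g_j=\eps/j,\qquad\vartheta_j=e^{-j/\sqrt\eps}.
\]
We work at levels $j\ge j_0$, where $j_0\ge4$ and $L^{j_0}\ge1+T\bar\nu(2)$. Let $\chi_j=\chi(\ell_j\cdot)$, $\tilde\chi_j=\chi(\ell_j\cdot/2)$ and $\varrho_j=\tau_j^{-1}\varrho(\cdot/\tau_j)$. Extending $z$ by zero to negative times, we define
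\begin{gather*}
\cG_{\le j}=\chi_j\cG,\qquad\cG_j=\cG_{\le j}-\cG_{\le j-1},\qquad
\kappa_j(r)=-\int_{r\vee2}^\infty\bar\nu'(s)\chi(2\ell_{j-1}s)\,ds,\\
z_{\le j}=\chi_j\,\varrho_j*z,\qquad z_j=z_{\le j}-z_{\le j-1},\qquad Z_j=\chi_jz-z_{\le j},
\end{gather*}
where $*$ is convolution in time. The multiplier $\kappa_j$ vanishes for $r\ge1/\ell_{j-1}$. Hence $\kappa_j\cG_j=0$ and $\kappa_j(z_j+Z_j)=\kappa_jZ_{j-1}$.

A \emph{slab} of level $j$ is a dyadic time interval of length $\tau_j$. A \emph{box} $Q$ is the product of a slab $I_Q$, cut off at time $T$, and a closed dyadic cube of side $\ell_j$. Its lowest corner is $(t_Q,x_Q)$. Boxes of different levels are nested, and there are at most $C_L^j$ boxes of level $j$. For a function $f\ge0$ on boxes we put
\[
\langle Q,Q'\rangle=1+\frac{|t_Q-t_{Q'}|}{\tau_j}+\frac{|x_Q-x_{Q'}|}{\ell_j},\qquad
f^{[m]}(Q)=\max_{Q'}\frac{f(Q')}{\langle Q,Q'\rangle^m},\qquad f^*=f^{[d+2]}.
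\]
Then $(f^{[m]})^{[m]}=f^{[m]}$. The map $f\mapsto f^*$ is bounded in $\ell^q$, and also in $\max_Q\|f(Q)\|_{L^r(\PP)}$.

\begin{definition}
(i) For $a:[0,T]\times\TT^d\to\mathbb C^d$, let $U_j|a|_Q$ be the supremum of
\[
|a(t,x)|,\quad\ell_j|\nabla a(t,x)|,\quad\frac{|a(t,x)-a(t',x)|}{(|t-t'|/\tau_j)^{0.6}},\quad
\frac{\ell_j|\nabla a(t,x)-\nabla a(t',x')|}{(|t-t'|/\tau_j)^{0.1}+(|x-x'|/\ell_j)^{0.2}}
\]
over $(t,x),(t',x)\in Q$ and $|x-x'|\le\ell_j$. The space $E_j$ has the norm $\max_Q|a|_Q$.

(ii) A \emph{stress} $S$ is the time derivative of a bounded, Borel, complex matrix valued function which is continuous in $t$. It is set to zero outside $[0,T]$. We put
\[
|S|_{Q,s}=\sup\frac{|\int_IS(t,x)dt|}{\omega_{j,s}(|I|)},
\]
the supremum being over dyadic $I\subset I_Q$ and $x$ in the cube of $Q$, where
\[
\frac{\omega_{j,s}(t)}{U_j^2\tau_j}=
\begin{cases}(t/\tau_j)^{0.7}+\ell_j^2(t/\tau_j)^{0.69},&s=0,1,\\ 2(t/\tau_j)^{0.7-s/100},&s=2,\dots,5.\end{cases}
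\]

(iii) A \emph{functional} of level $j$ is a holomorphic map $a\mapsto R[a]$ from the open unit ball of $E_j$ to stresses. It is required to be causal: $R[a]$ on $[0,t]$ depends only on $a$ on $[0,t]$. We put
\[
|R|_{Q,s}=\sup_a|R[a]|_{Q,s}+\sup_{a,b}|DR[a]b|_{Q,s},
\]
where $b$ ranges over the fields with $|b|_{Q'}\le\langle Q,Q'\rangle^{m_s}$ for all $Q'$. The norms $\|R\|_s$ and $\|R\|_{s;\ell^q}$ are the maximum and the $\ell^q$ norm of $Q\mapsto|R|_{Q,s}$. For random $R$, let $\|R\|_{s;L^r}=\max_Q\||R|_{Q,s}\|_{L^r(\PP)}$. For pairs $X=(R,z)$ we put $|X|_{Q,s}=|R|_{Q,s}+|z|_Q$.
\end{definition}

The norms decrease as $s$ grows; the index only records small losses of decay and of time regularity. Directly from the definition,
\begin{equation}\label{embed}
U_j\|a\|_{E_j}\le U_{j-1}\|a\|_{E_{j-1}},\qquad\text{so}\qquad\|a\|_{E_j}\le2L^{-1}\|a\|_{E_{j-1}}.
\end{equation}
Writing $|b|_{Q,\infty}=U_j^{-1}\sup_Q|b|$, we also have $|a\otimes b|_{Q,0}\le C|a|_{Q,\infty}|b|_{Q,\infty}$ and
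\begin{equation}\label{kernel}
|\cG_jS|_Q\le C_L\delta\,|S|_5^{[m_0]}(Q),\qquad
|(\kappa_j-\kappa_{j-1})\cE b|_{Q,0}\le C_*g_j\,|b|_\infty^{[m_0]}(Q).
\end{equation}
Indeed, in the units $\tau_j,\ell_j$ the symbol of $\cG_j$ is smooth and supported in a fixed annulus. Its kernel $G(t,x)$ and the derivatives of $G$ therefore decay exponentially in $t\ge0$ and like $|x|^{-2m_0}$ in $x$. With $\hat S(t)=\int_{t_Q}^tS$,
\[
\cG_jS(t)=G(0)*_x\hat S(t)+\int_0^\infty\partial_tG(r)*_x\hat S(t-r)\,dr.
\]
Splitting intervals into dyadic ones shows that $\hat S$ is H\"older continuous of order $0.65$, with increments of size $U_j^2\tau_j=\delta\ell_jU_j$ over a slab. This gives the first bound. The second holds because, in the same units, $\kappa_j-\kappa_{j-1}$ is a smooth compactly supported symbol of size $C_Lg_j\nu_j$.

\subsection{Removing one scale}
Let $\mathcal B_j$ be the convex set of pairs $X=(R,z)$ with $\|R\|_0\le1$ and $\|z\|_{E_j}\le\delta$. The values of the map $\cT_j$ below, and all functionals to which we apply the map $\cS_j$ of Section 2.3, are normed on the ball $\|a\|_{E_j}<1/4$ in place of the unit ball.

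\begin{lemma}\label{step}
For $X\in\mathcal B_j$ and $\|a\|_{E_j}<1/2$ the equation
\[
v=a+z+\cG_j(v\otimes v+R[v])
\]
has exactly one solution $v=v_j(a)$ in the unit ball. It is holomorphic in $(X,a)$, and $\|v-a\|_{E_j}\le1/8$, $\|D_av\|\le2$. The functional
\[
\cT_j(X)[a]=v\otimes v+R[v]-a\otimes a
\]
is holomorphic in $X$. In the norm $\|\cdot\|_0$ it is bounded by $C$ and $C$-Lipschitz on $\mathcal B_j$. Moreover
\begin{align}
|D\cT_j(X)X_1|_{Q,s}&\le C|X_1|_s^*(Q),&&1\le s\le5,\label{D1}\\
|D^k\cT_j(X)(X_1,\dots,X_k)|_{Q,s+1}&\le C\textstyle\prod_{l=1}^k|X_l|_s^*(Q),&&k=2,3,\ s\le4.\label{Dk}
\end{align}
\end{lemma}

\begin{proof}
Fix $s$ and consider the larger domain $\|R\|_s<2$, $\|z\|_{E_j}<1/4$, $\|a\|_{E_j}<1/2$. By \eqref{kernel} the equation is a contraction there if $\delta$ is small. This gives the claims on $v$, and shows that $\Phi(R,z,a)=v\otimes v+R[v]$ is bounded and holomorphic. A variation satisfies
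\[
\dot\Phi=\dot R[v]+v\otimes\dot v+\dot v\otimes v+DR[v]\dot v,\qquad\dot v=\dot a+\dot z+\cG_j\dot\Phi.
\]
We apply $f\mapsto f^{[m_s]}$ to both equations and absorb the term with the factor $C_L\delta$. This yields
\begin{equation}\label{loc}
|\dot\Phi|_{Q,s}\le C\big(|\dot R|_s+|\dot z|+|\dot a|\big)^{[m_s]}(Q),
\end{equation}
and the same bound for $|\dot v|_Q$. For $s=0$ we get $\|\cT_j\|_0\le C$, and Cauchy's estimate gives the Lipschitz bound.

Now take $k\le4$ directions $X_l$, each of type $R$, $z$ or $a$. Split each into pieces located at single boxes, by a smooth partition of unity for fields and by indicator functions for the values of functionals. For pieces located at $Q_1,\dots,Q_k$, use \eqref{loc} for the one farthest from $Q$ and Cauchy's estimate for the others. This gains the factor $\prod_l\langle Q,Q_l\rangle^{-m_s/4}$. Since $m_s/4=2m_{s+1}$, summation gives
\begin{equation}\label{multi}
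|D^k\Phi(X_1,\dots,X_k)|_{Q,s}\le C\textstyle\prod_l|X_l|_s^{[m_{s+1}]}(Q)
\end{equation}
for $X\in\mathcal B_j$ and $\|a\|_{E_j}\le1/4$. This implies \eqref{Dk}.

For \eqref{D1}, note that when $\dot a=0$,
\[
\dot\Phi=\dot R[v]+D_a\Phi\,(\cG_j\dot R[v]+\dot z).
\]
Differentiate in $a$ in a direction $b$ with $|b|_{Q'}\le\langle Q,Q'\rangle^{m_s}$. With $S=D\dot R[v]D_av\,b$, the result is
\[
S+D_a\Phi\,\cG_jS+D_a^2\Phi(b,\cG_j\dot R[v]+\dot z),
\]
and $|S|_{Q',s}\le C\langle Q,Q'\rangle^{m_s}|\dot R|_{Q',s}$. The last two terms are bounded by \eqref{loc} and \eqref{multi} with index $0$, since $m_s\le m_1$.
\end{proof}

\subsection{Changing the scale}
A functional $R$ of level $j$ gives, by \eqref{embed}, the functional of level $j-1$
\[
\cS_jR[a]=\tilde\chi_{j-1}R[a]-\int_{\TT^d}R[0]\,dx.
\]
Let $\Gamma$ be the group generated by the spatial translations and the point reflection. The reflection acts by $a(x)\mapsto-a(-x)$ on fields and on $W$, and by $S(x)\mapsto S(-x)$ on stresses. All operators above commute with $\Gamma$. The group preserves the norm of $E_j$ and changes $\|R\|_0$ by at most a factor $C$. A functional is \emph{symmetric} if it commutes with $\Gamma$.

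For coordinate vectors $e,e'$ let $b_{e,e'}=e\sin(2\pi e'\cdot x)/2\pi$. The \emph{marginal couplings} $c(R)=(c^1,c^2)$ are the distributions in time
\[
c^1=(DR[0]b_{e,e'})(\cdot,0),\qquad c^2=(D^2R[0](e,e'))(\cdot,0).
\]
They represent corrections to the viscosity and to the nonlinearity. We measure them by
\[
M_j(R)=\max_{I,e,e'}\frac1{\tau_j}\Big(\frac1{\nu_j}\Big|\int_Ic^1\Big|+\Big|\int_Ic^2\Big|\Big),
\]
where $I$ ranges over the slabs of level $j$. Then $M_{j-1}\le M_j$ and $M_j(R)\le C\|R\|_5$. If $R$ is symmetric, then
\begin{equation}\label{sym}
R[0]\text{ is constant in }x,\quad DR[0]e=0,\quad DR[0]b_{e,e'}=c^1\cos(2\pi e'\cdot x),\quad D^2R[0](e,e')=c^2.
\end{equation}
The operator $\cG_j$ annihilates all frequencies $|k|\le2\pi$. For symmetric $R$ and $z=0$ we therefore have $v_j(a)=a$ for constant $a$, and $Dv_j(0)b_{e,e'}=b_{e,e'}$. Hence
\begin{equation}\label{cons}
c(\cT_j(R,0))=c(R)=c(\cS_jR)\qquad\text{for symmetric }R.
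\end{equation}

For general $R$, the \emph{coefficients} at $Q$ are $R[0]$, $DR[0]b$ and $D^2R[0](b,b')$, where $b,b'$ are among the finitely many fields $U_je$ and $U_je\sin(2\pi e'\cdot(x-x_Q)/\ell_{j-1})$. Let $[R]_{Q,s}$ be the supremum, over coefficients $S$ and dyadic $I\subset I_Q$, of the average of $|\int_IS\,dt|/\omega_{j,s}(|I|)$ over the cube of $Q$. For $s=0$ we only admit $|I|\ge\tau_j\ell_j^{200}$. An \emph{observable of order $s$} is a deterministic linear form $o$ with $|o(R)|\le|R|_{Q,s}$ for some $Q$ and all $R$.

\begin{lemma}\label{scale}
Let $r\ge p$. The operator $\cS_j$ has norm at most $CL^3$ for $\|\cdot\|_s$ and for $\|\cdot\|_{s;L^r}$. Moreover
\begin{align}
\|\cS_jR\|_{s;\ell^q}&\le CL^{-\gamma}\|R\|_{s;\ell^q},\label{Sa}\\
\|\cS_jR\|_s&\le CL^{-\gamma}\|R\|_s+C_*M_j(R)&&\text{if $R$ is symmetric},\label{Sb}\\
\|\cS_jR\|_0&\le CL^{-\gamma}\|R\|_0+C_L\max_Q[R]_{Q,0},\label{Sc}\\
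\|\cS_jR\|_{s;L^r}&\le CL^{-\gamma}\|R\|_{s;L^r}+C_L\sup_o\|o(R)\|_{L^r}&&\text{if }s\ge2,\label{Sd}
\end{align}
where $o$ ranges over the observables of order $s-1$.
\end{lemma}

\begin{proof}
Subtracting the spatial mean of $R[0]$ at most doubles the norms, as well as the maximum and the moments of $[R]_{Q,s}$. We may thus assume that this mean vanishes.

Let $\hat Q$ be a box of level $j-1$. We write $\langle\hat Q,Q\rangle$ for its distance, at level $j-1$, from the box containing $Q$. Let $I\subset I_{\hat Q}$ be dyadic. It consists of $k\le L^2$ slabs of level $j$, or lies in one, in which case we put $k=1$. For $x$ in the cube of $\hat Q$,
\begin{equation}\label{avg}
\frac{|\int_I\tilde\chi_{j-1}S(t,x)dt|}{\omega_{j-1,s}(|I|)}\le C\Big(\frac{L^2}k\Big)^{0.7}L^{-d}\sum_Q\langle\hat Q,Q\rangle^{-2m_0}|S|_{Q,s},
\end{equation}
where the sum runs over the boxes in these $k$ slabs. Here $|S|_{Q,s}$ may be replaced by the spatial average of $|\int_{I\cap I_Q}S|/\omega_{j,s}(|I\cap I_Q|)$.

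We apply this to $S=R[a]$ and $S=DR[a]b$, with $a,b$ as in the definition of the norm at $\hat Q$. In both cases $|S|_{Q,s}\le C\langle\hat Q,Q\rangle^{m_s}|R|_{Q,s}$. The power of $\langle\hat Q,Q\rangle$ is absorbed in \eqref{avg}, and we omit it below. H\"older's inequality produces the factor $(L^2/k)^{0.7}L^{-d}(kL^d)^{1-1/q}$. It is monotone in $k$, equals $L^{1.4-d/q}\le L^{-0.1}$ for $k=1$, and equals $L^{-2/(d+1)}$ for $k=L^2$. This proves \eqref{Sa}.

The right side of \eqref{avg} is also at most $CL^2$ times a weighted maximum over $Q$. In $L^r(\PP)$ such a maximum costs a factor $CL^{(d+2)/r}\le CL^{0.01}$. This gives the bound $CL^3$.

For the other estimates put $a_Q=a(t_Q,x_Q)$ and
\[
p_Qa=a_Q+\sum_{e'}\partial_{e'}a(t_Q,x_Q)\,\frac\ell{2\pi}\sin\frac{2\pi e'\cdot(x-x_Q)}\ell,\qquad\ell\in\{\ell_{j-1},1\}.
\]
At level $j$ we have $|a-a_Q|^{[m_s]}(Q)\le CL^{-2}$ and $|a-p_Qa|^{[m_s]}(Q)\le CL^{-2.2}$, and likewise for $b$. On boxes with $\langle Q,Q'\rangle\le L$ this is Taylor's formula. On the others each term is at most $CL^{-1}(\langle Q,Q'\rangle/L)^{m_s}$. Cauchy's estimate and \eqref{embed} now give
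\begin{align*}
R[a]&=R[0]+DR[0]p_Qa+\tfrac12D^2R[0](a_Q,a_Q)+\text{remainder},\\
DR[a]b&=DR[0]p_Qb+D^2R[0](a_Q,b_Q)+\text{remainder},
\end{align*}
with $|\text{remainder}|_{Q,s}\le CL^{-2.2}|R|_{Q,s}$. By \eqref{avg} the remainders contribute the first terms on the right of \eqref{Sb}--\eqref{Sd}.

Take $\ell=\ell_{j-1}$. The explicit terms are then bounded combinations of coefficients, and are controlled by $[R]_{Q,s}$. If $s=0$ and $|I|<\tau_j\ell_j^{200}$, no expansion is needed, because $\omega_{j,0}(|I|)\le2L^{-0.62}\omega_{j-1,0}(|I|)$. This proves \eqref{Sc}.

A slab contains $2^l$ dyadic intervals of length $2^{-l}\tau_j$, and for them $\omega_{j,s-1}/\omega_{j,s}\le2^{-l/100}$ if $s\ge2$. Bounding the supremum over $I$ by an $\ell^r$ sum gives $\|[R]_{Q,s}\|_{L^r}\le C\sup_o\|o(R)\|_{L^r}$. This proves \eqref{Sd}.

For \eqref{Sb} take $\ell=1$ and use \eqref{sym}. Only the terms containing $c^1$ and $c^2$ remain. Their integral over a slab is at most $C_*M_j(R)\tau_jU_{j-1}^2$, which suffices when $|I|\ge\tau_j$. Their norm at level $j$ is at most $CL^{-2}\|R\|_s$, which suffices when $|I|<\tau_j$, by \eqref{avg} with $k=1$.
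\end{proof}

\subsection{The noise and the effective equations}
Let $\cZ_j(Q)$ be the largest of $|z_j|_Q$, $|Z_j|_{Q,\infty}$ and $|Z_{j-1}|_{Q,\infty}$. It is a seminorm of $W$, and we write $\cZ_j^h$ for its value at $\int_0^\cdot h$. The event $H_j=\{\max_Q\cZ_j(Q)\le\delta\}$ is $\Gamma$-invariant.

\begin{lemma}\label{gauss}
For $r\ge2$,
\[
\|\cZ_j^h\|_{\ell^q}\le C_*\sqrt{g_j}\,\|h\|_{\mathcal H},\qquad
\|\cZ_j(Q)\|_{L^r}\le C_*\sqrt{rg_j},\qquad\PP(H_j^c)\le\vartheta_j^2.
\]
\end{lemma}

\begin{proof}
Replace $\xi$ by $h$ with $\|h\|_{\mathcal H}=1$, and restrict to the frequencies $1/\ell_{i-1}<|k|\le1/\ell_i$, where $1\le i\le j+1$. There $\phi\le C_L\phi_i$ with $\phi_i^2=g_i\nu_i^3\ell_i^{d-4}$. Hence $\|z\|_{L^2}+\tau_i\|\partial_tz\|_{L^2}\le C_L\tau_i\phi_i$. Also $\|z-\varrho_j*z\|_{L^2}\le\tau_j\|\partial_tz\|_{L^2}$. It follows that each $f\in\{z_j,Z_j,Z_{j-1}\}$ satisfies
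\[
\|(\tau_j\partial_t)^l(\ell_i\nabla)^{l'}f\|_{L^2}\le C_L\tau_j\phi_i
\]
for $l'\le d+2$ and $l\le1$, and also for $l=2$ if $f=z_j$.

Apply the Sobolev embedding on sets of size $\tau_j\times\ell_i^d$. Each meets at most $C_L(\ell_i/\ell_j)^d$ boxes. The contribution to $\|\cZ_j^h\|_{\ell^q}$ is therefore at most
\[
\frac{C_L\tau_j\phi_i}{U_j(\tau_j\ell_i^d)^{1/2}}\Big(\frac{\ell_i}{\ell_j}\Big)^{d/q}
\le C_*\sqrt{g_i}\Big(\frac{\nu_i}{\nu_j}\Big)^{3/2}\Big(\frac{\ell_j}{\ell_i}\Big)^{2-d/q}
\le C_*\sqrt{g_j}\,\big(4L^{-2/(d+1)}\big)^{j-i}.
\]
Summing over $i$ gives the first bound. By duality the same estimates bound the variances of the Gaussian fields and of their increments. Kolmogorov's criterion gives $\E\cZ_j(Q)\le C_*\sqrt{g_j}$, and Gaussian concentration gives the second bound. Finally $\PP(H_j^c)\le C_L^je^{-j/(C_*\eps)}$.
\end{proof}

A function $f$ is \emph{$\lambda$-Lipschitz on} an event $G$ if $|f(W^h)-f(W)|\le\lambda\|h\|_{\mathcal H}$ whenever $W,W^h\in G$.

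\begin{lemma}\label{conc}
Let $f$ be complex valued and $\lambda$-Lipschitz on $G$, with $\PP(G)\ge1/2$. For $r\ge2$,
\begin{align*}
\|1_G(f-\E f)\|_{L^r}&\le C\lambda\sqrt r+C\|f\|_{L^2}\PP(G^c)^{1/2},\\
\|f-\E f\|_{L^r}&\le C\lambda\sqrt r+C\|f\|_{L^{2r}}\PP(G^c)^{1/(2r)}.
\end{align*}
\end{lemma}

\begin{proof}
We may take $f$ real. Let $m$ be a median of $f$ given $G$. By Borell's inequality \cite{Bor75}, the Cameron-Martin neighbourhood of radius $t$ of a set of probability at least $1/4$ has a complement of probability at most $Ce^{-t^2/4}$. Applied to $G\cap\{f\le m\}$ and $G\cap\{f\ge m\}$, this gives $\PP(G,\,|f-m|>\lambda t)\le Ce^{-t^2/4}$. The rest is H\"older's inequality.
\end{proof}

A \emph{trajectory} is a sequence of functionals satisfying
\begin{equation}\label{RG}
R_{j-1}=\cS_j\big(\cT_j(R_j,z_j)+\cK_j\big),\qquad\cK_j[a]=(\kappa_j-\kappa_{j-1})\cE(a+Z_{j-1}).
\end{equation}
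It is \emph{good down to level $j$} if $H_i$ holds and $\|R_i\|_0\le1$ at all its levels $i\ge j$. The effective equation of level $j$ is
\begin{equation}\label{eff}
a=y+z_{\le j}+\cG_{\le j}\big(a\otimes a+R_j[a]+\kappa_j\cE(a+Z_j)\big).
\end{equation}
Let $\|a\|_{E_{j-1}}<1$ and $v=v_j(a)$. Then $\|v\|_{E_j}\le1/4$ and $\kappa_j\cE(v+Z_j)=\kappa_j\cE(a+Z_{j-1})$. The bracket in \eqref{eff} for $(j,v)$ and the one for $(j-1,a)$ thus have the same image under $\cG_{\le j-1}$. Consequently
\begin{equation}\label{equiv}
a\text{ solves \eqref{eff} at level }j-1\iff v_j(a)\text{ solves \eqref{eff} at level }j.
\end{equation}
The \emph{finite trajectory} of height $n$ starts from $R_n[a]=(a+Z_n)\otimes(a+Z_n)-a\otimes a$. If $y=e^{-tA}u_0+\cI f$ with divergence free $u_0$ and $f$, then \eqref{eff} at level $n$ says that $u^n=a+Z_n$ solves
\begin{equation}\label{trunc}
\partial_tu^n+\chi_nP\dv(u^n\otimes u^n)=(\bar\nu-\kappa_n)\Delta u^n+\chi_n\phi P\xi+f,\qquad u^n(0)=u_0.
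\end{equation}

\section{Convergence of the effective stress}
Let $G$ be a $\Gamma$-invariant event. We consider random functionals $R$ of level $j$ on $G$ which are strongly measurable and $\Gamma$-equivariant functions of $W$, and we extend them by zero. Then $\E R$ is symmetric. These properties are preserved by \eqref{RG}. Let $\Lip(R)$ be the Lipschitz constant on $G$ for the norm $\|\cdot\|_{1;\ell^q}$, and define the seminorm
\[
\cN_j(R;G)=\max\Big\{\sup_G\|R\|_0,\ \frac{\Lip(R)}{K\sqrt{g_j}},\ \frac{\|R-\E R\|_{2;L^{2p}}}{K'\sqrt{g_j}},\ \frac{M_j(\E R)}{g_j^\beta}\Big\}.
\]
For any given $C_*$ we have $\vartheta_j^{1/(4p)}\le C_*^{-j}g_j^2$ for all $j$, once $\eps$ is small. Removing an event of probability $O(\vartheta_j)$ thus changes the expectations and moments below by $O(g_j^2)$. We call such errors \emph{negligible}.

\begin{proposition}\label{apriori}
Let $\Theta j\le n\le\Theta^2j$ and $\PP(G^c)\le3\vartheta_n$. Let $R_n^\lambda$ be affine in $\lambda\in\mathbb C$, with $\cN_n(R_n^\lambda;G)\le1$ for $|\lambda|\le1$. Then there is an invariant event $G'\subset G$ with $\PP(G'^c)\le\vartheta_j$ on which all the trajectories starting from $R_n^\lambda$, $|\lambda|\le1$, are good down to level $j$, with $\|R_i^\lambda\|_0\le1/10$ for $j\le i<n$. Moreover $\cN_j(R_j^\lambda;G')\le1/10$, and the constant and linear parts of $R_j=R_j^\lambda$ satisfy
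\begin{equation}\label{small}
g_j^{-1/2}\|R_j[0]\|_{4;L^p}+\|DR_j[0]\|_{4;L^p}\le C_*(2^{-j}+g_j^\beta).
\end{equation}
\end{proposition}

\begin{proof}
Let $G_n=G\cap H_n$. Let $G_{i-1}$ be the part of $G_i\cap H_{i-1}$ on which $R_{i-1}^\lambda$ and its images under $\Gamma$ have norm $\|\cdot\|_0\le1/10$ for all $|\lambda|\le1$. We extend $R_i^\lambda$ by zero outside $G_i$, drop $\lambda$, and put
\[
X_i=1_{G_i}(R_i,z_i),\qquad R_i^+=\cT_i(X_i)+1_{G_i}\cK_i.
\]
Then $R_{i-1}=1_{G_{i-1}}\cS_iR_i^+$ and $\|R_i^+\|_0\le C$. Since $z_i$ has zero spatial mean, translation invariance gives $\bar X_i:=\E X_i=(\E R_i,0)$. We prove by downward induction that
\begin{equation}\label{ind}
\PP(G_i^c)\le4\vartheta_i,\qquad M_{i+1}(\E R_{i+1}^+)\le2g_n^\beta,
\end{equation}
the second claim being void for $i=n$. Assume \eqref{ind} from level $n$ down to level $i$. Steps 1--4 draw consequences at level $i$. Steps 5 and 6 prove \eqref{ind} at level $i-1$ when $i>j$.

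\emph{Step 1: the Lipschitz bound.} Integrate \eqref{D1} along a segment in $\mathcal B_i$ and use Lemma \ref{gauss}. This gives $\Lip(R_i^+)\le C\Lip(R_i)+C_*\sqrt{g_i}$ on $G_i$. By \eqref{Sa}, for large $L$,
\[
\Lip(R_{i-1})\le\tfrac1{20}\Lip(R_i)+C_*\sqrt{g_i}.
\]
If $K\ge20C_*$, we obtain $\Lip(R_i)\le K\sqrt{g_i}/10$ for $i<n$.

\emph{Step 2: moments.} Comparing $\cT_i(X_i)$ with $\cT_i(\bar X_i)$ by \eqref{D1}, we get
\[
\|R_i^+-\E R_i^+\|_{2;L^{2p}}\le C\|R_i-\E R_i\|_{2;L^{2p}}+C_*\sqrt{g_i}.
\]
By Step 1 and Lemma \ref{conc}, the observables of order $1$ of $R_i^+-\E R_i^+$ have $L^{2p}$ norm at most $C_*\sqrt{g_i}$. Using these bounds at level $i+1$ in \eqref{Sd},
\[
\|R_i-\E R_i\|_{2;L^{2p}}\le\tfrac1{20}\|R_{i+1}-\E R_{i+1}\|_{2;L^{2p}}+C_*\sqrt{g_i}.
\]
For large $K'$ the left side is therefore at most $K'\sqrt{g_i}/10$ for $i<n$.

We now fix $\beta$ and $\Theta$. By Lemmas \ref{step} and \ref{scale}, the composition of $\cS_{i+1}$ with $\mathcal L_i=D\cT_i(\bar X_i)(\cdot,0)$ has norm at most $1/4$ for $\|\cdot\|_{3;\ell^q}$. It has norm at most $\Lambda=CL^3$ for $\|\cdot\|_{3;L^r}$, $r\ge p$. Define $\beta\le1/4$ by $(4\Lambda)^{2\beta}=2$, and choose an integer $\Theta$ with $\Theta^\beta\ge30$. From here on constants may depend on $\Theta$, so that all $g_i$ are comparable to $g:=g_n$. Put $b_i=2^{-(n-i)}+g^\beta$.

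\emph{Step 3: the mean.} Define the noiseless trajectory by
\[
R_n^\circ=0,\qquad X_i^\circ=(R_i^\circ,0),\qquad R_{i-1}^\circ=\cS_i\cT_i(X_i^\circ).
\]
It is symmetric and vanishes to third order at $a=0$. Its marginal couplings are thus zero, and \eqref{Sb} gives $\|R_i^\circ\|_0\le1$. Let $\mu_i=\|\E R_i-R_i^\circ\|_2$. By \eqref{D1} and Step 2, $\|\E R_i^+-\cT_i(X_i^\circ)\|_2\le C\mu_i+C_*\sqrt g$. Then \eqref{Sb} and \eqref{ind} give $\mu_i\le\frac14\mu_{i+1}+C_*g^\beta$. Hence $\mu_i\le C_*b_i$.

\emph{Step 4: the fluctuations are nearly Gaussian.} Define linear functions of $W$ by
\[
\hat R_n=0,\qquad\hat X_i=(\hat R_i,z_i),\qquad\hat R_{i-1}=\cS_iD\cT_i(X_i^\circ)\hat X_i.
\]
Steps 1 and 2 apply to this recursion. They bound the Lipschitz constant of $\hat X_i$, and $\|\hat X_i\|_{2;L^{2p}}$, by $C_*\sqrt g$. Put
\[
Y_n=R_n-\E R_n,\qquad Y_i^+=R_i^+-\E R_i^+-D\cT_i(X_i^\circ)\hat X_i,\qquad Y_{i-1}=\cS_iY_i^+.
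\]
The pair $X_i'=\hat X_i+(Y_i,0)$ is centred. It differs from $X_i$ by a constant on $G_i$, and from $X_i-\bar X_i$ by a negligible error. We claim that
\begin{equation}\label{Y}
\|Y_i\|_{4;L^p}\le C_*b_i\sqrt g.
\end{equation}
Write $Y_i^+=\mathcal L_iY_i+B_i+B_i'$, where
\[
B_i=\big(D\cT_i(\bar X_i)-D\cT_i(X_i^\circ)\big)\hat X_i,\qquad
B_i'=R_i^+-\E R_i^+-D\cT_i(\bar X_i)X_i'.
\]
The term $B_i$ is linear in $W$. By \eqref{Dk} and Step 3, its Lipschitz constant for $\|\cdot\|_{3;\ell^q}$ and its norm $\|B_i\|_{3;L^p}$ are at most $C_*b_i\sqrt g$. The term $B_i'$ is centred and $C_*\sqrt g$-Lipschitz on $G_i$, with $\|B_i'\|_{3;L^{2p}}\le C_*$. By Taylor's formula and \eqref{Dk}, it also satisfies $\|B_i'\|_{3;L^p}\le C_*g$.

Iterate the equation for $Y_i^+$ up to level $n$, and apply an observable $o$ of order $3$. The contribution of $B_{i+l}'$ has $L^p$ norm at most $C_*\Lambda^lg$. By Lemma \ref{conc} it is also at most $C_*4^{-l}\sqrt g$, because the error term $C_*\Lambda^l\vartheta_{i+l}^{1/(2p)}$ is smaller than this. The contributions of $B_{i+l}$ and of $\mathcal L_nY_n$ are estimated by Lemma \ref{conc} as well. Therefore
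\[
\|o(Y_i^+)\|_{L^p}\le C_*\sqrt g\Big(4^{-(n-i)}+\sum_{l=0}^{n-i}\big(4^{-l}b_{i+l}+\min\{4^{-l},\Lambda^l\sqrt g\}\big)\Big)\le C_*b_i\sqrt g,
\]
since the minimum is at most $2^{-l}g^\beta$. Now \eqref{Sd} gives $\|Y_{i-1}\|_{4;L^p}\le\frac14\|Y_i\|_{4;L^p}+C_*b_i\sqrt g$, and \eqref{Y} follows.

\emph{Step 5: the marginal couplings.} Expand $\cT_i(X_i)$ to second order around $\bar X_i$ and take expectations. The linear term vanishes, and by \eqref{Dk} the remainder is $O(g^{3/2})$. In the quadratic term, replace $\bar X_i$ by $X_i^\circ$ and $X_i-\bar X_i$ by $\hat X_i$. By \eqref{Dk}, Step 3 and \eqref{Y},
\[
\|\E\cT_i(X_i)-\cT_i(\bar X_i)-\Pi_i\|_5\le C_*b_ig,\qquad
\Pi_i:=\tfrac12\E\,D^2\cT_i(X_i^\circ)(\hat X_i,\hat X_i).
\]
By \eqref{cons}, $c(\E R_i^+)=c(\E R_i)+c\big(\Pi_i+(\kappa_i-\kappa_{i-1})\cE\big)$, up to an error $C_*b_ig$ measured by $M_i$. Also $c(\E R_i)=c(\E R_{i+1}^+)$ up to a negligible error. In the Appendix we prove the cancellation
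\begin{equation}\label{loop}
M_i\Big(\sum_{l=i}^n\Pi_l+(\kappa_n-\kappa_{i-1})\cE\Big)\le C_*g_i.
\end{equation}
Summing over the levels and using $ng=\eps$, we obtain for small $\eps$
\[
M_i(\E R_i^+)\le g^\beta+C_*g+C_*g\sum_{l=i}^nb_l\le g^\beta+C_*g+C_*\eps g^\beta\le2g^\beta.
\]

\emph{Step 6: the uniform bound.} Apply \eqref{Sb} to $\E R_i^+$ and \eqref{Sc} to $R_i^+-\E R_i^+$:
\[
\|\cS_iR_i^+\|_0\le CL^{-\gamma}+C_*g^\beta+C_L\max_Q[R_i^+-\E R_i^+]_{Q,0}.
\]
The first two terms are as small as we wish, by the choice of $L$ and $\eps$. The last is a maximum of at most $C_L^i$ spatial averages of absolute values of observables. These have order $1$, because $\omega_{i,0}=\omega_{i,1}$. By Step 1, Lemma \ref{conc} and Minkowski's inequality, each average has $L^r$ norm at most $C_*\sqrt{rg}$ on $G_i$, for every $r\ge2$. On $G_i$ it therefore exceeds a fixed small threshold with probability at most $e^{-i/(C_*\eps)}$.

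By Lemmas \ref{step} and \ref{scale}, $R_i^+$ is $C_L^n$-Lipschitz in $\lambda$. It is thus enough to consider $C_*^i$ values of $\lambda$. We conclude that
\[
\PP(G_{i-1}^c)\le4\vartheta_i+\vartheta_{i-1}^2+C_*^ie^{-i/(C_*\eps)}\le\vartheta_{i-1},
\]
which closes the induction.

Take $G'=G_j$. We have $M_j(\E R_j)\le3g_n^\beta\le g_j^\beta/10$, so $\cN_j(R_j;G')\le1/10$ by Steps 1 and 2. Finally $\hat R_j[0]=0$, $\E R_j[0]=0$ and $DR_j^\circ[0]=0$. Hence \eqref{small} follows from \eqref{Y} and Steps 2 and 3.
\end{proof}

The iteration maps a ball holomorphically into a much smaller one. It is therefore a contraction.

\begin{proposition}\label{contr}
Let $n\ge\Theta^kj$ with $k\ge1$, and $\PP(G^c)\le3\vartheta_n$. Suppose that $\cN_n(R_n;G)$ and $\cN_n(R_n';G)$ are at most $1/8$. Then there is an invariant event $G'\subset G$ with $\PP(G'^c)\le\vartheta_j$ on which both trajectories are good down to level $j$, with all norms $\|\cdot\|_0$ at most $1/8$, and
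\[
\|R_j-R_j'\|_0\le2^{-k}.
\]
Both $R_j$ and $R_j'$ satisfy $\cN_j(\cdot\,;G')\le1/10$ and \eqref{small}.
\end{proposition}

\begin{proof}
First let $\Theta j\le n\le\Theta^2j$, and suppose that $\cN_n(R_n'-R_n;G)\le\rho$ with $0<\rho\le1/4$. Apply Proposition \ref{apriori} to $R_n^\lambda=R_n+\lambda(R_n'-R_n)/(2\rho)$. On $G'$ the functional $R_j^\lambda$ is holomorphic in $\lambda$, so
\[
R_j'-R_j=\frac1{2\pi\mathrm i}\oint_{|\lambda|=1}\frac{2\rho\,R_j^\lambda}{\lambda(\lambda-2\rho)}\,d\lambda.
\]
Since $\cN_j(\cdot\,;G')$ is a seminorm, $\cN_j(R_j'-R_j;G')\le4\rho/10\le\rho/2$. In general, take $k$ maximal and repeat this along the levels $n,\Theta^{k-1}j,\dots,\Theta j,j$, starting with $\rho=1/4$.
\end{proof}

\begin{proposition}\label{limit}
To every profile one can assign a random \emph{infinite trajectory} $(R_j)$, almost surely good down to some finite level, with the following property. Let $R^l$ be infinite trajectories, or finite ones with heights tending to infinity. Suppose that their profiles agree with the given one on intervals increasing to $[2,\infty)$. Then along a deterministic subsequence, almost surely, there is $J$ such that $R^l$ is good down to level $J$ for large $l$, and $\|R_j^l-R_j\|_0\to0$ for all $j\ge J$.
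\end{proposition}

\begin{proof}
The initial functional of a finite trajectory satisfies $\cN_n(R_n;H_n)\le1/8$, if $\delta$ is small and $K,K'$ are large. This follows from Lemma \ref{gauss} and $\E1_{H_n}Z_n=0$.

Take two profiles which agree on $[2,2/\ell_i]$, where $i=\Theta^kj$, and finite trajectories $R,R'$ for them of heights at least $\Theta i$. By Proposition \ref{contr} each has $\cN_i\le1/10$ on an event of probability at least $1-\vartheta_i$. Both then have $\cN_i\le1/8$ on the intersection. Below level $i$ they obey the same recursion, so we can apply Proposition \ref{contr} again. With probability at least $1-\vartheta_j$,
\begin{equation}\label{cauchy}
R,R'\text{ are good down to level $j$ with norms at most }\tfrac18,\quad\text{and}\quad\|R_j-R_j'\|_0\le2^{-k}.
\end{equation}

Let $R^l$ be the finite trajectory of height $l\Theta^{l^2+1}$ for the given profile. Apply \eqref{cauchy} to $R^l,R^{l+1}$ with $j=l$ and $k=l^2$. By the Borel-Cantelli lemma it holds for all $l\ge J$, with $J$ random and, as we may assume, large. One step of \eqref{RG} is $C_L$-Lipschitz for $\|\cdot\|_0$. Induction on $l$, and downward induction on $j$, now give for $J\le j\le l$
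\[
\|R_j^{l+1}-R_j^l\|_0\le C_L^l2^{-l^2},\qquad\|R_j^{l+1}\|_0\le\tfrac18+\sum_{l'\ge J}C_L^{l'}2^{-l'^2}\le\tfrac14.
\]
The limits $R_j=\lim_lR_j^l$ define the infinite trajectory, which we continue downwards as long as it is good. By Fatou's lemma, \eqref{cauchy} remains true for infinite trajectories. For a general sequence $R^l$, pass to a subsequence for which \eqref{cauchy} applies to $R^l,R$ with $j=l$ and $k=l^2$, and argue in the same way.
\end{proof}

\section{Inviscid limit}
Let $\mathcal U$ be the space of divergence free, mean zero fields in $\cC^{3/2}$. Let $\cY$ be the parabolic H\"older space of order $1.2$ on $[0,T]\times\TT^d$. Since $U_j\to\infty$, the norms $\|y\|_{E_j}$ tend to zero uniformly on bounded subsets of $\cY$.

On a dyadic block $|k|\asymp M$ the semigroup $e^{-tA}$ has $L^\infty$ norm at most $Ce^{-t\bar\nu(M)M^2/C}$, and $(\log M)^{-1}\lesssim\bar\nu(M)\lesssim1$. For $y=e^{-tA}u_0+\cI f$ with $(u_0,f)\in\cC^{3/2}\times L^\infty\cC^{-1/2}$, the blocks of $y$ and $\partial_ty$ are therefore $O(M^{-1.4})$ and $O(M^{0.6})$. So $(u_0,f)\mapsto y$ is bounded into $\cY$, and $y$ converges in $\cY$ when the profiles converge as in Proposition \ref{limit}. Fields given on $[0,T']$, $T'\le T$, are extended constantly in time.

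\begin{definition}\label{sol}
Fix a trajectory and $y\in\cY$. Suppose that the trajectory is good down to level $j$, and that \eqref{eff} has a solution $a_j$ on $[0,T']$ with $\|a_j\|_{E_j}<1$. Put $a_i=v_i(a_{i-1})$ for $i>j$. We then call
\[
u=\lim_{i\to\infty}(a_i+Z_i)
\]
a \emph{solution} on $[0,T']$. For a trajectory of height $n$ we put $u=a_n+Z_n$.
\end{definition}

The increments of $a_i+Z_i$ are $(\chi_i-\chi_{i-1})z+w_i$, where $w_i=\cG_i(a_i\otimes a_i+R_i[a_i])$. They are bounded by $U_i\le\bar\nu(2)/\ell_i$ and have frequencies in $[1/\ell_{i-1},2/\ell_i]$. So the limit exists in $C([0,T'];\cC^\eta)$ for $\eta<-1$, and it is bounded in $\cC^{-1}$. By the identity preceding \eqref{equiv},
\begin{equation}\label{proj}
a_i=\chi_iu+(1-\chi_i)y-Z_i\quad(i<n),\qquad a_n=u-Z_n,
\end{equation}
with $n=\infty$ for an infinite trajectory.

\begin{lemma}\label{det}
Let $R^l\to R$ as in the conclusion of Proposition \ref{limit}, and let $y^l\to y$ in $\cY$.

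(a) There is at most one solution for $(R,y)$ on any $[0,T']$, and there is one for small $T'$.

(b) Let $u$ be a solution on $[0,T']$. Then there is $j$ such that, for large $l$, $(R^l,y^l)$ has a solution $u^l$ on $[0,T']$ with $\|a_i^l\|_{E_i}\le1/4$ for all $i>j$. Moreover $a_i^l\to a_i$ in $E_i$, and $u^l\to u$ in $C([0,T'];\cC^\eta)$ for $\eta<-1$.

(c) Suppose that $R^l$ has finite height $n_l$ and that $u^l$ solves \eqref{trunc} on $[0,T']$ with the data corresponding to $y^l$. Suppose that for some $j$ and all large $l$ the fields \eqref{proj} satisfy $\|a_i^l\|_{E_i}\le1/2$ for $j\le i\le n_l$. Then $u^l$ converges to a solution for $(R,y)$ on $[0,T']$.
\end{lemma}

\begin{proof}
By \eqref{equiv} we may work at any sufficiently high fixed level $j$. The bracket in \eqref{eff} is causal and holomorphic, with bounded derivative on the unit ball. The field $\cG_{\le j}S$ has finitely many Fourier modes, each H\"older continuous of order $0.69$ in time. If $S$ vanishes before time $t$, the $E_j$ norm of $\cG_{\le j}S$ on $[0,t+t']$ is thus at most $C(j)t'^{\,0.09}\max_Q|S|_{Q,0}$. This gives uniqueness. It also gives local existence, because $\|y+z_{\le j}\|_{E_j}\le1/4$ for large $j$.

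Solving on successive short intervals shows that the linearisation of \eqref{eff} is invertible on $[0,T']$. By the implicit function theorem, $a_j$ is a holomorphic function of $(R_j,y)$ near any solution. Lemma \ref{step} and the uniform bound on the increments now give (b).

In (c), $a_{n_l}^l$ solves \eqref{eff} at level $n_l$. If $a_i^l$ solves it at level $i$, then \eqref{proj} gives
\[
a_i^l=a_{i-1}^l+z_i+\cG_i(a_i^l\otimes a_i^l+R_i^l[a_i^l]).
\]
So $a_i^l=v_i(a_{i-1}^l)$ by uniqueness in Lemma \ref{step}, and $a_{i-1}^l$ solves \eqref{eff} by \eqref{equiv}. We descend in this way to a fixed level $j\ge J$. The fields $a_j^l-y^l-z_{\le j}$ are precompact in $E_j$, by the gain of time regularity, and any limit point of $a_j^l$ solves \eqref{eff} for $(R,y)$. Convergence follows from (b) and uniqueness.
\end{proof}

For the force \eqref{noise} and any $\nu\ge0$, formula \eqref{FNS} gives $\bar\nu^3\ge c_d\alpha^{-1}(\log r)^{-\alpha}$. There is thus $\alpha_0=\alpha_0(d)>0$ such that for $\alpha\le\alpha_0$ the pair $(\sigma,\bar\nu)$ satisfies Definition \ref{prof}, even with $\eps/2$ in place of $\eps$. Let $u^\nu$ be the solution for its infinite trajectory and $y=e^{-tA}u_0$. By causality the constructions for different horizons $T$ are consistent. Hence $u^\nu$ is adapted, and the supremum $\zeta^\nu$ of its times of existence is a stopping time for the usual filtration.

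We say that processes $u_N$ with life times $\zeta_N$ converge to $u^\nu$ \emph{locally in probability} if, for all $T,\kappa>0$ and $\eta<-1$,
\[
\PP\Big(\zeta^\nu>T,\ \text{and either }\zeta_N\le T\text{ or }\sup_{t\le T}\|u_N(t)-u^\nu(t)\|_{\cC^\eta}>\kappa\Big)\to0.
\]

\begin{theorem}\label{main}
Let $d\ge3$, $0<\alpha\le\alpha_0(d)$, $\nu\ge0$ and $u_0\in\mathcal U$. Almost surely $\zeta^\nu>0$, and on $[0,\zeta^\nu)$ the process $u^\nu$ is locally bounded in $\cC^{-1}$ and continuous in $\cC^\eta$ for $\eta<-1$. It has the following properties.

(i) \emph{Smooth approximations.} Let $\theta\in C_c^\infty([0,\infty))$ be non-negative and equal to $1$ near $0$. Let $\nu_N\to\nu$ with $\nu_N^3(\log N)^\alpha\to\infty$. Then the maximal classical solutions of \eqref{NS} with viscosity $\nu_N$ and force $\theta(|\nabla|/N)\phi(|\nabla|)\xi$ converge to $u^\nu$ locally in probability.

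(ii) \emph{Inviscid limit.} As $\nu\to0$, $u^\nu\to u^0$ locally in probability.

(iii) \emph{The equation.} Let $u_M=\chi(|\nabla|/M)u^\nu$. For every divergence free trigonometric polynomial $\varphi$,
\[
\langle u^\nu(t)-u_0-\phi(|\nabla|)W(t),\varphi\rangle
=\nu\int_0^t\langle u^\nu,\Delta\varphi\rangle ds+\lim_{M\to\infty}\int_0^t\langle u_M\otimes u_M,\nabla\varphi\rangle ds.
\]
The limit holds in probability on $\{\zeta^\nu>T\}$, uniformly in $t\le T$.

(iv) \emph{The inviscid spectrum.} Let $t>0$ and $\bar\nu(r)=(c_d/\alpha)^{1/3}(\log r)^{-\alpha/3}$. As $M\to\infty$, in probability on $\{\zeta^0>t\}$,
\[
\sum_{M\le|k|<2M}|\hat u^0(t,k)|^2\ \Big/\sum_{M\le|k|<2M}\frac{(d-1)\phi(|k|)^2}{2\bar\nu(|k|)|k|^2}\ \longrightarrow\ 1.
\]
\end{theorem}

\begin{proof}
The first assertion follows from Lemma \ref{det}(a) and the remarks after Definition \ref{sol}.

(i) Let $\sigma_N=\theta(\cdot/N)^2\sigma$, and define $\bar\nu_N$ by \eqref{FNS} for $(\nu_N,\sigma_N)$. For large $N$ this is a profile. Indeed, on an initial interval $[2,cN]$ we have $\sigma_N=\sigma$ and $\bar\nu_N^3\ge c_d\alpha^{-1}(\log r)^{-\alpha}$. Beyond it, $r^l|\sigma_N^{(l)}|=o(\nu_N^3/\log r)$.

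On $[2,cN]$ we also have $\bar\nu_N^3=\bar\nu^3+s_N$, with a constant $s_N\to0$. Replace $\bar\nu_N^3$ by $\bar\nu_N^3-s_N\chi(\cdot/r_N)$. If $r_N\to\infty$ slowly enough, the result is still a profile for the same equation, and it agrees with $(\sigma,\bar\nu)$ on $[2,r_N]$. Proposition \ref{limit} and Lemma \ref{det}(b) apply to every subsequence. The solutions for these profiles therefore converge to $u^\nu$ locally in probability.

It remains to see that they are classical. We use the known mechanism by which smallness of the high frequencies in $\cC^{-1}$ gives regularity \cite{CS10}. Fix $N$, and approximate the solution on $[0,T']$ by solutions $u^n$ of \eqref{trunc}, using Lemma \ref{det}(b). Choose a large level $j$ beyond the support of $\sigma_N$ and write $u^n=a_j^n+Z_j+w$. The first two terms are bounded in $L^\infty\cC^1$, uniformly in $n$, and
\[
w=(\chi_n-\chi_j)\cG(u^n\otimes u^n),\qquad\|w\|_{L^\infty\cC^{-1}}\le C_L\delta\nu_N.
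\]
The paraproduct estimates \cite[Theorems 2.82 and 2.85]{BCD11} give $\|w\otimes w\|_{\cC^{1/2}}\le C\|w\|_{\cC^{-1}}\|w\|_{\cC^{3/2}}$. By the Schauder estimate,
\[
\|w\|_{L^\infty\cC^{3/2}}\le C_L\delta\|w\|_{L^\infty\cC^{3/2}}+C'(1+\|w\|_{L^\infty\cC^{1/2}}),
\]
with $C'$ independent of $n$. The first term is absorbed since $\delta$ is small, and the second by interpolation with $\cC^{-1}$. Thus $u^n$ converges uniformly, and the limit is a bounded solution of \eqref{mild}. Bounded mild solutions are unique and classical.

(ii) Modify the profile of $u^\nu$ in the same way, with $\nu^3$ in place of $s_N$. The solutions for the modified profiles converge to $u^0$. We must check that the modification changes neither the solution nor its life time.

The two profiles have the same $\sigma$, and the same $\bar\nu$ outside a bounded interval. So they have the same $\bar\nu-\kappa_n$, and hence the same equation \eqref{trunc}, for large $n$. Their fields $z$, and their fields $y$, differ in finitely many modes, by functions which are $C^1$ in time. The two versions of \eqref{proj} therefore differ by terms bounded in $\cY$, whose $E_i$ norms tend to zero as $i\to\infty$. We conclude by applying Lemma \ref{det}(b) to one profile and Lemma \ref{det}(c) to the other.

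The probability bounds in the rest of the proof are derived for finite trajectories, uniformly in the height. They pass to $u=u^\nu$ by Lemma \ref{det}(b) and Fatou's lemma.

(iii) Choose $i$ with $1/\ell_{i-1}<2M\le1/\ell_i$, and put
\[
O[a]=\big(\chi(|\nabla|/M)(a+Z_i)\big)^{\otimes2}-a\otimes a-R_i[a].
\]
For fixed $j$ and large $M$, \eqref{eff} and \eqref{proj} give
\begin{equation}\label{weak}
\chi_j(u-y-z)=\cG_{\le j}\big(u_M\otimes u_M+\kappa_i\cE u-O[a_i]\big).
\end{equation}
Let $G\subset H_i$ be the event from Proposition \ref{contr} with $\cN_i(R_i;G)\le1/10$. The marginal couplings of $\E1_G(O+R_i)$ vanish, so Lemma \ref{gauss} gives $\cN_i(O;G)\le C_*$.

We now store $O$ in the pressure. For a matrix entry $O^{ab}$ put $R_i'=R_i+c\,O^{ab}\Id$, where $c>0$ is a constant so small that $\cN_i(R_i';G)\le1/8$. Since $\cG$ annihilates multiples of the identity matrix, the trajectories $R$ and $R'$ have the same maps $v_l$. Up to a spatial constant,
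\[
(R_j'-R_j)[a]=c\,\tilde\chi_jO^{ab}[v_i\circ\dots\circ v_{j+1}(a)]\,\Id.
\]
If $i\ge\Theta^kj$, Proposition \ref{contr} bounds the norm of this by $2^{-k}$, outside an event of probability $\vartheta_j$. On $\{\zeta^\nu>T\}$ we may insert $a=a_j$, except on an event whose probability tends to zero as $j\to\infty$. Let $M\to\infty$ and then $j\to\infty$. Each Fourier mode of $\cG O[a_i]$ tends to zero in probability, uniformly in time. Since $\kappa_i\to\bar\nu-\nu$ on each mode, applying $\partial_t+A$ to \eqref{weak} and integrating in time gives (iii).

(iv) The modes of $z(t)$ are independent up to conjugation, and $\E|\hat z(t,k)|^2=(d-1)\phi^2(1-e^{-2tA})/(2A)$. So the claim holds for $z$ in place of $u^0$. For $M\asymp1/\ell_j$ the denominator is of order $g_jU_j^2$, and $y$ is bounded. Since $w_j=(\chi_j-\chi_{j-1})(u-y-z)$, it suffices to show that $\|w_j(t)\|_{L^2}=o(\sqrt{g_j}\,U_j)$ in probability.

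Let $Q_i$ be nested boxes containing $(t,x)$, and let $j'=\lfloor j/2\rfloor$. We work on the intersection of the events of Proposition \ref{contr} for the levels $j',\dots,j$, and may assume $\|a_{j'}\|_{E_{j'}}<1$. The equation for $v_i$ and \eqref{kernel} give
\[
|a_i|^*(Q_i)\le CL^{-1}|a_{i-1}|^*(Q_{i-1})+C\big(|z_i|+|R_i[0]|_4\big)^*(Q_i).
\]
Hence $|a_j|^*(Q_j)\le F$, where
\[
F=2^{j'-j}+C\sum_{j'<i\le j}2^{i-j}\big(|z_i|+|R_i[0]|_4\big)^*(Q_i).
\]
By Lemma \ref{gauss} and \eqref{small}, $\|F\|_{L^4(\PP)}\le C_*\sqrt{g_j}$ for large $j$. The proof of \eqref{multi} shows that $|R_j[a]-R_j[0]-DR_j[0]a|_{Q,0}\le C|a|^*(Q)^2$ for $\|a\|_{E_j}\le1/4$. Thus
\[
|w_j(t,x)|\le CU_j\big(F^2+F\,|DR_j[0]|_4^*(Q_j)+|R_j[0]|_4^*(Q_j)\big).
\]
By \eqref{small} the right side is $o(\sqrt{g_j}\,U_j)$ in $L^2(\PP)$, uniformly in $x$. Integration over $x$ and Chebyshev's inequality finish the proof.
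\end{proof}

\section{Strong Feller Property}
Let $u(t;u_0)$ be the solution of Theorem \ref{main}, with life time $\zeta(u_0)$. For $t\ge\zeta(u_0)$ we set it equal to a cemetery point $\dagger$. For a bounded measurable function $\Psi$ on the distributions together with $\dagger$, put $P_t\Psi(u_0)=\E\Psi(u(t;u_0))$.

\begin{theorem}\label{SF}
Let $d=3$, $0<\alpha\le\alpha_0(3)$, $\nu\ge0$ and $t>0$. The law of $u(t;u_0)$ depends continuously on $u_0\in\mathcal U$ in total variation. In particular, $P_t\Psi$ is continuous on $\mathcal U$ for every bounded measurable $\Psi$.
\end{theorem}

\begin{proof}
As in \cite{HM18,ZZ17}, we compensate a change of the initial value by a shift of the noise built from the derivative of the solution. Fix $u_0$ and $t_0\in(0,t)$. Let $x_0,x_1\in\mathcal U$ be within distance $\kappa$ of $u_0$. We show that, as $\kappa\to0$,
\begin{equation}\label{tv}
P_t\Psi(x_1)\le P_t\Psi(x_0)+\PP(\zeta(u_0)\le t_0)+o(1),
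\end{equation}
uniformly over $x_0,x_1$ and over $0\le\Psi\le1$ with $\Psi(\dagger)=0$. The theorem follows by exchanging $x_0$ and $x_1$ and letting $t_0\to0$.

Put $x_\lambda=x_0+\lambda(x_1-x_0)$ for $\lambda\in[0,1]$. Let $u^n(\cdot;x_\lambda)$ solve \eqref{trunc} with $f=0$, where $n$ runs through the subsequence of Proposition \ref{limit}. Suppose that $\zeta(u_0)>t_0$ and that $\kappa$ is below a positive random threshold. By the proof of Lemma \ref{det}, there is a level $j$ at which the fields $a_j^n(\cdot;x_\lambda)$ exist on $[0,t_0]$ for large $n$. They converge in $E_j$ together with their $\lambda$-derivatives, uniformly in $\lambda$, and these derivatives are $O(\kappa)$. From $\|D_av_i\|\le2$ and \eqref{embed} we get
\begin{equation}\label{der}
U_i\|\partial_\lambda a_i^n\|_{E_i}\le C(W)2^i\kappa\le C(W)\ell_i^{-1/5}\kappa,\qquad j\le i\le n.
\end{equation}
Hence $\partial_\lambda u^n\to\partial_\lambda u$ in $C([0,t_0];\cC^{-1/4})$, uniformly in $\lambda$, and the limit has norm at most $C(W)\kappa$.

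Choose a smooth $\psi:\mathbb R_+\to[0,1]$ with $\psi(0)=0$ and $\psi=1$ on $[t_0/2,\infty)$. Define
\[
f(s)=\psi'(s)\,\partial_\lambda u(s;x_\lambda)\big|_{\lambda=\psi(s)}
\]
if $s<\zeta(x_{\psi(s)})$ and this field has $\cC^{-1/4}$ norm at most $\sqrt\kappa$. Otherwise put $f(s)=0$. The process $f$ is adapted, divergence free and of mean zero. In three dimensions $\phi(r)\gtrsim r^{1/3}$, so $h=\phi^{-1}f$ satisfies the deterministic bound $\|h\|_{\mathcal H}\lesssim\sqrt\kappa$. By Girsanov's theorem and Pinsker's inequality, the law of $W^h$ is absolutely continuous with respect to that of $W$, and their total variation distance is $O(\sqrt\kappa)$. In particular Proposition \ref{limit} holds almost surely for $W^h$.

Let $G$ be the event that $\zeta(u_0)>t_0$ and that $\kappa$ is below the threshold, which we lower so that $f$ is never truncated. Then $\PP(G^c)\to\PP(\zeta(u_0)\le t_0)$. On $G\cap\{\zeta(x_1)>t\}$ choose $T'\in(t,\zeta(x_1))$ and put
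\[
\tilde u^n(s)=u^n(s;x_{\psi(s)}),\qquad s\le T'.
\]
This field solves \eqref{trunc} with initial value $x_0$, noise $W$ and force $f^n=\psi'\partial_\lambda u^n$. Equivalently, it solves \eqref{trunc} with noise $W^h$ and force $f^n-\chi_nf$, which tends to zero in $L^\infty\cC^{-1/2}$. The corresponding fields $\tilde y^n$ thus converge to $e^{-sA}x_0$ in $\cY$.

Let $\tilde a_i^n$ be given by \eqref{proj} for $\tilde u^n$, $\tilde y^n$ and $W^h$. Then
\[
\tilde a_i^n(s)-a_i^n(s;x_{\psi(s)})=1_{i<n}(1-\chi_i)\big(\tilde y^n(s)-e^{-sA}x_{\psi(s)}\big)-\chi_i(\cI f-\varrho_i*\cI f)(s).
\]
The right side is bounded in $\cY$, uniformly in $i$ and $n$. By \eqref{der} and Lemma \ref{det}(b), the $E_i$ norm of $s\mapsto a_i^n(s;x_{\psi(s)})$ is at most $1/4+o(1)$ as $i\to\infty$, uniformly in large $n$. So Lemma \ref{det}(c) applies to the noise $W^h$. The solution with noise $W^h$ and initial value $x_0$ therefore exists on $[0,T']$, and at time $t$ it equals the solution with noise $W$ and initial value $x_1$. Consequently
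\[
P_t\Psi(x_1)\le\E\Psi\big(u(t;x_0)(W^h)\big)+\PP(G^c)\le P_t\Psi(x_0)+O(\sqrt\kappa)+\PP(G^c),
\]
which is \eqref{tv}.
\end{proof}

\section*{Appendix}
We prove \eqref{loop}, in the notation of the proof of Proposition \ref{apriori}.

\emph{Reduction to a Gaussian computation.} For small $\eta\in\mathbb C$ define $R_n^\eta=0$ and $R_{l-1}^\eta=\cS_l\cT_l(R_l^\eta,\eta z_l)$. Then $R_l^\eta=R_l^\circ+\eta\hat R_l+\eta^2R_l^{(2)}+O(\eta^3)$, where
\[
\E R_{l-1}^{(2)}=\cS_l\big(D\cT_l(X_l^\circ)(\E R_l^{(2)},0)+\Pi_l\big).
\]
These expectations are symmetric. Differentiating \eqref{cons}, we find $\sum_{l=i}^nc(\Pi_l)=c(\E R_{i-1}^{(2)})$. Put $\chi^\sharp=\chi_n-\chi_{i-1}$ and $z^\sharp=z_{\le n}-z_{\le i-1}$. Composing the steps of the recursion gives, up to a term independent of $a$ and $x$,
\[
R_{i-1}^\eta[a]=\tilde\chi_{i-1}(V\otimes V-a\otimes a),\qquad V=a+\eta z^\sharp+\chi^\sharp\cG(V\otimes V).
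\]

Write $\E[\hat z^\sharp(s,k)\otimes\overline{\hat z^\sharp(t,k)}]=\mathsf c_k(s,t)P_k$, where $P_k$ is the symbol of $P$. Then $|\mathsf c_k|\le C\phi^2/A$ at frequency $k$. Only frequencies with $1/(2\ell_{i-1})\le|k|\le2/\ell_n$ contribute below. We call those with $4/\ell_{i-1}\le|k|\le1/(2\ell_n)$ the bulk, and the others the edge. In the bulk $z^\sharp=\varrho_n*z$, so for $s\le t$
\[
\mathsf c_k(s,t)=\frac{\phi^2}{2A}\Big(e^{-(t-s)A}-e^{-(t+s)A}+O\big((\tau_nA)^{1/2}\big)\Big).
\]
Put $g(k)=\eps/\log|k|$. We use the bounds
\begin{equation}\tag{A.1}\label{sums}
\sum_{\rm edge}\frac{g(k)}{|k|^d}\le Cg_i,\qquad
\sum_{\rm bulk}\frac{g(k)}{|k|^d}\Big(\frac1{|k|}+g(k)+(\tau_nA)^{1/2}+\frac1{\tau_iA}\Big)\le C_Lg_i.
\end{equation}
The term with $g(k)^2$ sums to $O(\eps g_i)$, and the other bulk terms give geometric series over dyadic shells.

\emph{The nonlinearity.} For a constant field $a$ we have $V=a+\eta V_1+\eta^2V_2+O(\eta^3)$, with $\E V_2=0$ and $V_1=z^\sharp-\chi^\sharp\cI(a\cdot\nabla V_1)$. So $c^2$ is the second derivative in $a$ of $\E V_1\otimes V_1$. The frequency $k$ contributes at most $C|k|^2\phi^2/A^3\le Cg(k)|k|^{-d}$. In the bulk we replace $z^\sharp$ by $z$, at a relative cost $O((\tau_nA)^{1/2})$. Then
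\[
\hat V_1(t,k)=\int_0^te^{-(t-s)(A+\mathrm ia\cdot k)}\phi P_k\,d\hat W(s,k),
\]
whose covariance does not depend on real $a$. This is Galilean invariance. By \eqref{sums}, $|c^2|\le C_Lg_i$.

\emph{The viscosity.} Let $b=b_{e,e'}$ and $w=\chi^\sharp\cG(z^\sharp\otimes b+b\otimes z^\sharp)$. Since $\E\cG(z^\sharp\otimes z^\sharp)=0$, the coupling $c^1(t)$ is $\E[w\otimes z^\sharp](t,0)$ plus its transpose. In Fourier variables,
\begin{gather*}
\E[w\otimes z^\sharp](t,0)=-\frac1{4\pi}\sum_k\big(F(k,2\pi e')-F(k,-2\pi e')\big),\\
F(k,k')=\chi^\sharp(k+k')P_{k+k'}\big[(e\cdot(k+k'))P_k+e\otimes P_kk'\big]\int_0^te^{-(t-s)A(k+k')}\mathsf c_k(s,t)\,ds.
\end{gather*}
The first derivative of $F$ in $k'$ is at most $Cg(k)\bar\nu(|k|)|k|^{-d}$, and the bound for the second has another factor $|k|^{-1}$. The edge thus contributes $O(g_i\nu_i)$.

In the bulk we make four replacements. We replace the difference quotient by the derivative, drop the derivative of $\bar\nu$, and replace $z^\sharp$ by $z$. Finally we replace the time integral by its limit $\phi^2/\big(2A(k)(A(k)+A(k+k'))\big)$ as $t\to\infty$. Relative to the bound above, the errors are $O(|k|^{-1})$, $O(g(k))$, $O((\tau_nA)^{1/2})$ and $O(e^{-tA})$. The average of the last over a slab of level $i$ is at most $1/(\tau_iA)$. So all four are covered by \eqref{sums}. With $\hat k=k/|k|$, what remains of $e'\cdot\nabla_{k'}F(k,0)$ is
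\[
\frac{\phi^2}{4A^2}\Big[(e\cdot e')P_k+P_ke\otimes P_ke'-(e\cdot\hat k)\,\hat k\otimes P_ke'-(e\cdot\hat k)(e'\cdot\hat k)P_k\Big].
\]
We replace $\sum_k$ by $(2\pi)^{-d}\int dk$, at a further relative cost $O(|k|^{-1})$. The spherical average of $\hat k\otimes\hat k$ is $\Id/d$, and that of $(e\cdot\hat k)(e'\cdot\hat k)\,\hat k\otimes\hat k$ is
\[
\mathsf M=\frac{(e\cdot e')\Id+e\otimes e'+e'\otimes e}{d(d+2)}.
\]
The average of the square bracket is therefore $(1-\frac3d)e\otimes e'+(1-\frac2d)(e\cdot e')\Id+3\mathsf M$. Adding the transpose gives
\[
\frac{d-1}{d+2}\Big(e\otimes e'+e'\otimes e+\frac{2(d+1)}d(e\cdot e')\Id\Big)=\frac{d-1}{d+2}\,\cE b(0).
\]
Since $\phi^2/A^2=\sigma\bar\nu^{-2}|k|^{-d}$, up to an error $C_Lg_i$ in $M_i$ we have
\[
c^1=-\frac{c_d}3\int_{1/\ell_i}^{1/\ell_n}\frac{\sigma(r)}{\bar\nu(r)^2}\frac{dr}r\ \cE b(0).
\]
By the last condition in Definition \ref{prof}, the scalar factor is $-(\bar\nu(1/\ell_i)-\bar\nu(1/\ell_n))$ up to an error $Cg_i\nu_i$. On the other hand, $(\kappa_n-\kappa_{i-1})(2\pi)$ equals $\bar\nu(1/\ell_i)-\bar\nu(1/\ell_n)$ up to an error $C_Lg_i\nu_i$. The two main terms cancel, which proves \eqref{loop}.\hfill$\Box$

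\begin{thebibliography}{99}
\bibitem{Agr26} A. Agresti, On the absence of blow-up in the 3D Navier-Stokes equations with transport noise, arXiv:2607.15140.
\bibitem{ABK26} S. Armstrong, A. Bou-Rabee, T. Kuusi, Superdiffusion and anomalous regularization in self-similar random incompressible flows, arXiv:2601.22142.
\bibitem{AV25} S. Armstrong, V. Vicol, Anomalous diffusion by fractal homogenization, Ann. PDE 11 (2025).
\bibitem{BCD11} H. Bahouri, J.-Y. Chemin, R. Danchin, Fourier Analysis and Nonlinear Partial Differential Equations, Springer, 2011.
\bibitem{Bor75} C. Borell, The Brunn-Minkowski inequality in Gauss space, Invent. Math. 30 (1975), 207--216.
\bibitem{CK21} G. Cannizzaro, J. Kiedrowski, Stationary stochastic Navier-Stokes on the plane at and above criticality, arXiv:2110.03959.
\bibitem{CSZ23} F. Caravenna, R. Sun, N. Zygouras, The critical 2d stochastic heat flow, Invent. Math. 233 (2023), 325--460.
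\bibitem{CS10} A. Cheskidov, R. Shvydkoy, The regularity of weak solutions of the 3D Navier-Stokes equations in $B^{-1}_{\infty,\infty}$, Arch. Ration. Mech. Anal. 195 (2010), 159--169.
\bibitem{DD02} G. Da Prato, A. Debussche, Two-dimensional Navier-Stokes equations driven by a space-time white noise, J. Funct. Anal. 196 (2002), 180--210.
\bibitem{DM79} C. DeDominicis, P. C. Martin, Energy spectra of certain randomly-stirred fluids, Phys. Rev. A 19 (1979), 419--422.
\bibitem{DS26} Y. Deng, H. Shen, The four-dimensional Anderson model: a case study for critical SPDEs, arXiv:2607.10105.
\bibitem{Duc21} P. Duch, Flow equation approach to singular stochastic PDEs, arXiv:2109.11380.
\bibitem{EH70} C. J. Earle, R. S. Hamilton, A fixed point theorem for holomorphic mappings, Proc. Sympos. Pure Math. 16 (1970), 61--65.
\bibitem{FL21} F. Flandoli, D. Luo, High mode transport noise improves vorticity blow-up control in 3D Navier-Stokes equations, Probab. Theory Related Fields 180 (2021), 309--363.
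\bibitem{FNS77} D. Forster, D. R. Nelson, M. J. Stephen, Large-distance and long-time properties of a randomly stirred fluid, Phys. Rev. A 16 (1977), 732--749.
\bibitem{GR26} S. Gabriel, T. Rosati, Fluctuations in the weakly coupled 4D Anderson Hamiltonian, arXiv:2602.22509.
\bibitem{GK85} K. Gawedzki, A. Kupiainen, Gross-Neveu model through convergent perturbation expansions, Comm. Math. Phys. 102 (1985), 1--30.
\bibitem{GIP15} M. Gubinelli, P. Imkeller, N. Perkowski, Paracontrolled distributions and singular PDEs, Forum Math. Pi 3 (2015), e6.
\bibitem{Hai14} M. Hairer, A theory of regularity structures, Invent. Math. 198 (2014), 269--504.
\bibitem{HM18} M. Hairer, J. Mattingly, The strong Feller property for singular stochastic PDEs, Ann. Inst. Henri Poincar\'e Probab. Stat. 54 (2018), 1314--1340.
\bibitem{HR24} M. Hairer, T. Rosati, Global existence for perturbations of the 2D stochastic Navier-Stokes equations with space-time white noise, Ann. PDE 10 (2024).
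\bibitem{HZ25} M. Hairer, W. Zhao, Ergodicity of 2D singular stochastic Navier-Stokes equations, Probab. Math. Phys. 6 (2025).
\bibitem{HZZ23} M. Hofmanov\'a, R. Zhu, X. Zhu, Global existence and non-uniqueness for 3D Navier-Stokes equations with space-time white noise, Arch. Ration. Mech. Anal. 247 (2023).
\bibitem{JP24} R. Jin, N. Perkowski, Fractional stochastic Landau-Lifshitz Navier-Stokes equations in dimension $d\ge3$: existence and (non-)triviality, arXiv:2403.04911.
\bibitem{KRYZ25} S. Kotitsas, M. Romito, Z. Yang, X. Zhu, Gaussian fluctuations for the stochastic Landau-Lifshitz Navier-Stokes equation in dimension $d\ge2$, arXiv:2512.04567.
\bibitem{Kup16} A. Kupiainen, Renormalization group and stochastic PDEs, Ann. Henri Poincar\'e 17 (2016), 497--535.
\bibitem{LOTT24} P. Linares, F. Otto, M. Tempelmayr, P. Tsatsoulis, A diagram-free approach to the stochastic estimates in regularity structures, Invent. Math. 237 (2024).
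\bibitem{YO86} V. Yakhot, S. A. Orszag, Renormalization group analysis of turbulence. I. Basic theory, J. Sci. Comput. 1 (1986), 3--51.
\bibitem{ZZ15} R. Zhu, X. Zhu, Three-dimensional Navier-Stokes equations driven by space-time white noise, J. Differential Equations 259 (2015), 4443--4508.
\bibitem{ZZ17} R. Zhu, X. Zhu, Strong-Feller property for Navier-Stokes equations driven by space-time white noise, arXiv:1709.09306.
\end{thebibliography}
\end{document}
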